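\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Minimizers of anisotropic perimeters with fractal singular sets}
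\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct entire minimizers of the $\Phi$--perimeter, with $\Phi$ a real-analytic and uniformly convex norm, whose singular set is totally disconnected and has non-integer Hausdorff dimension. This dimension can be placed in any prescribed interval, in a suitably large ambient dimension. Moreover, the phenomenon is stable: it occurs for all nearby minimizers of all nearby norms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the singularities of sets that minimize the anisotropic perimeter
$$P_\Phi(E,\Omega)=\int_{\Omega\cap\partial^*E}\Phi^o(\nu_E)\,d\mathcal H^{N-1}.$$
Here $\Omega\subseteq\R^N$ is open, $\Phi$ is a smooth and uniformly convex norm, and $\Phi^o$ is its dual. The boundary of a minimizer is smooth outside a closed set $\Sigma(E)$ with $\mathcal H^{N-3}(\Sigma(E))=0$ \cite{SSA,Fi}. Singular minimizing cones exist in $\R^4$ \cite{Mor}, and they lead to nonlinear entire minimal graphs \cite{MY}. These singular sets also govern the anisotropic total variation: Bellettini, Novaga and Kholmatov \cite{BNK} proved that the subgraph of a minimizer has locally Lipschitz boundary outside the singular sets of its level sets. Apart from its size, little is known about $\Sigma(E)$.

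For the Euclidean perimeter, $\Sigma(E)$ is countably $(N-8)$-rectifiable \cite{Si95,NV}. Almgren asked whether the singular set of an area minimizer can be a Cantor-type set of non-integer dimension \cite{Br}. Simon \cite{Si23} constructed stable minimal hypersurfaces with prescribed singular sets, and Liu \cite{Li26} showed that they are minimizing; see \cite{Li21} for higher codimension. These constructions fit a smooth ambient metric to the desired set, and they do not apply to real-analytic or translation invariant functionals. Fractal singularities are also expected to disappear under generic perturbations \cite{Li23}. For hypersurfaces and $N\le11$, all singularities do \cite{HS,CMS,CMSW}.

In Theorem \ref{thm:main} we answer the anisotropic version of Almgren's question, for a functional that is both analytic and translation invariant: {\it given $0\le\mathfrak a<\mathfrak b$, there are a dimension $N$, a real-analytic and uniformly convex norm $\Phi$ on $\R^N$, and an entire minimizer of $P_\Phi$ whose singular set is totally disconnected and has Hausdorff dimension in $(\mathfrak a,\mathfrak b)$. In a fixed ball, the same holds for every nearby minimizer of every nearby norm.} Thus the fractal structure is generated by the equation, and no small perturbation removes it. In Corollary \ref{cor:TV} we obtain a minimizer of the anisotropic total variation all of whose nontrivial level sets have such singularities. Our $N$ is large, and we do not decide whether $\dim\Sigma(E)$ can exceed $N-4$.

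The examples are close to $\bC\times\R^K$, where $\bC\subset\R^{2m}$ is the Simons cone. To first order they are graphs of functions $r^{-\Gamma}Y(r,s)$, where $r$ is the distance from the axis, $s\in\R^K$, and $r^{-\Gamma}$ is the positive Jacobi field of $\bC$. Singular points correspond to critical points of $Y(0,\cdot)$ with value zero. We replace $\bC$ by a slowly rotating hypersurface, whose normal determines $\log r$ modulo a period. A norm can then impose on $Y$ a prescribed nonlinear equation, periodic in $\log r$, which for large $m$ is almost parabolic.

In Section \ref{sec:par} we find a parabolic equation that splits one saddle into many saddles of the same shape, with different values. In Section \ref{sec:model} we repeat this at all scales and in many groups of variables, so that the critical values overlap. In Section \ref{sec:norm} we define the norm, and in Section \ref{sec:reg} we show that all the remaining points are regular. Section \ref{sec:main} contains the main results. The rotating hypersurface is constructed in the Appendix.

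Several ideas come from earlier work. Stability through overlapping branches is the mechanism of the blenders of Bonatti and D\'iaz \cite{BD}. Heat flow is known to create critical points \cite{Da}. Choosing the integrand to fit a solution goes back to \cite{Mor,Moo}. Our blow-up near the cylinder follows Simon \cite{Si93} and Sz\'ekelyhidi \cite{Sz}, with the barrier of De Philippis and Paolini \cite{DP}.

\section{Notation and preliminaries}

\subsection{Perimeters}
We call $\Phi$ {\it elliptic} if $\Phi^o$ is smooth away from the origin and $D^2\Phi^o(\nu)$ is positive definite on $\nu^\perp$. Minimizers are understood with respect to compact perturbations, and $\dim$ is Hausdorff dimension. For a one-homogeneous $\Psi$ we set $H_\Psi f:=\div D\Psi(\nabla f)$. We use the following facts about minimizers.
\begin{itemize}
\item[(P1)] They satisfy density estimates. If $\Phi_h\to\Phi$, minimizers of $P_{\Phi_h}$ subconverge to a minimizer of $P_\Phi$, with local Hausdorff convergence of the boundaries.
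\item[(P2)] If $E$ is sufficiently close to a half-space in $B_1$, then $\partial E\cap B_{1/2}$ is a smooth graph with small $C^1$ norm. The constants depend only on $N$ and on two-sided bounds for $\Phi^o$ and its tangential Hessian \cite{Fi}.
\item[(P3)] If a smooth $f$ satisfies $f\le0$ on $E$ near $X\in\partial E$, $f(X)=0$ and $\nabla f(X)\ne0$, then $H_{\Phi^o}f(X)\le0$. The same holds for the complement of $E$.
\end{itemize}

\subsection{The Simons cone}
Write $x=x'+ix''\in\mathbb C^m=\R^{2m}$, $r=|x|$ and $n=2m-1$, with $m$ large. Let
$$F:=\tfrac12(|x'|^4-|x''|^4),\qquad \bC:=\{F=0\},\qquad S:=\bC\cap\{r=1\}.$$
Then $|\nabla F|=r^3$ on $\bC$, and $H_{|\cdot|}F=hF/r^5$ with $h$ smooth, positive and zero-homogeneous \cite{DP}. The Jacobi operator of $\bC$ is $\cJ=\partial_r^2+\frac{n-1}r\partial_r+r^{-2}(\Delta_S+n-1)$. In order of degree, its homogeneous solutions of locally finite energy are:
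\begin{itemize}
\item $r^{-\Gamma}$, where $\Gamma^2-(n-2)\Gamma+n-1=0$ and $\Gamma=1+\frac1m+O(m^{-2})$;
\item the translations $e\cdot\nu$, of degree $0$;
\item the rotations $r^{-1}x'\cdot Tx''$, of degree $1$, which form a space $\cR$;
\item fields of degree at least $\gamma_*$, for some $\gamma_*>1$.
\end{itemize}
Also, $\cJ r^{-j}=-c_jr^{-j-2}$ with $c_j>0$ for $j=2,3,4$.

\begin{lemma}[\textbf{Behaviour at the axis}]\label{lem:axis}
Let $w$ solve $\cJ w+\div_s(A\nabla_sw)=0$ in an open subset of $\bC\times\R^K$, away from $\{r=0\}$. Assume that $A$ is uniformly elliptic and $|w|\le r^{-3}$. Then locally $|w|\le Cr^{-\Gamma}$. If $A=A(r,s)$, then
$$w=r^{-\Gamma}Z+\sum_aZ_a\nu_a+\sum_bZ'_b\varrho_b+O(r^{\gamma_*}),$$
where $(\varrho_b)$ is a basis of $\cR$. Each term is a solution, and the coefficients are locally H\"older functions of $(r,s)$ up to $r=0$, with uniform bounds.
\end{lemma}

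\begin{proof}
Caccioppoli's inequality on dyadic shells shows that $w/r$ and $\nabla w$ are locally in $L^2$ up to the axis. Hence $r^\Gamma w$ is a weak solution of an equation in divergence form, with weight $r^{-2\Gamma}$ and no lower order terms.

If $A=A(r,s)$, expand $w$ in eigenfunctions of $\Delta_S$. The coefficient of a field of degree $\gamma$ solves such an equation on $\{r>0\}$, with weight $r^{n-1+2\gamma}$. The $L^2(S)$ norm of the remainder, divided by $r^{\gamma_*}$, is a subsolution. All these weighted spaces are doubling and satisfy a Poincar\'e inequality, so the De Giorgi--Nash--Moser estimates apply \cite{St}.
\end{proof}

The next result is proved in the Appendix. We put $\zeta(x):=\sum_jx_j^2\in\mathbb C$.

\begin{proposition}[\textbf{Rotating hypersurfaces}]\label{prop:rot}
Let $\lambda>1$ and $\eps>0$. There are a smooth one-homogeneous $\Psi$ invariant under $x\mapsto e^{it}x$, a diffeomorphism $\Theta_1$ of the unit sphere, and a number $\omega\neq0$, with the following properties.
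\begin{itemize}
\item[(a)] On the sphere, $\Psi$ and $\Theta_1$ are $\eps$-close in $C^5$ to $1$ and to the identity. Moreover $|\omega|<\eps$ and $\pi/2\in(\omega\log\lambda)\mathbb Z$.
\item[(b)] If $\Theta(x):=re^{i\omega\log r}\Theta_1(x/r)$, then $M:=\Theta(\bC)$ is $\Psi$-stationary.
\item[(c)] There is a smooth zero-homogeneous map $\mathsf r:\{|\zeta(\nu)|>\eps|\nu|^2\}\to(0,\infty)/\lambda^{\mathbb Z}$ with $\mathsf r(e^{it}\nu)=e^{t/\omega}\mathsf r(\nu)$ and $\mathsf r(\nu_M(x))=|x|$.
\item[(d)] Identify $M$ with $\bC$ through $\Theta$. There is a space $\cV=\R(x\cdot\nu_M)\oplus\cV_0$ of Jacobi fields on $M$, of degrees near $1$, which tends to $\cR$ as $\eps\to0$. For a suitable norm, $\varrho\mapsto\lambda\varrho(\cdot/\lambda)$ is a strict contraction of $\cV_0$.
\end{itemize}
\end{proposition}

\section{Splitting of critical points}\label{sec:par}

The aim of this section is to construct the nonlinearity. Fix an integer $J\ge100$.

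\begin{definition}[\textbf{Pulses}]
A {\it pulse} is a smooth function $G(\tau,p)$ on $[0,\infty)\times\R^d$, even and uniformly convex in $p$, such that $G(\tau,0)=0$, $D_p^3G$ has compact support, and $G=|p|^2/2$ for $\tau$ outside a compact subset of $(0,1)$.
\end{definition}

We solve the equation
\begin{equation}\label{par}
Y_\tau+\div D_pG(\tau,\nabla Y)=0
\end{equation}
for decreasing $\tau$. For a symmetric matrix $Q$ let $\Pi_Q:=\frac12s\cdot Qs-\tau\tr Q$. If $Q$ is invertible, there is a unique solution $Y^Q$ such that $Y^Q-\Pi_Q$ is bounded and vanishes for $\tau\ge1$. All derivatives of this difference in $(\tau,s,Q)$ are bounded, locally uniformly in $Q$ \cite{LSU}. We call $Y^Q(0,\cdot)$ the {\it output} of $Q$.

We say that a function has {\it property} (V) if the following holds. It has exactly $4J-1$ critical points, all nondegenerate. Their values are at distance less than $a/10$ from an arithmetic progression of step $a>0$ with $J+1$ terms. Each term corresponds to at most four critical points, and each of $J$ consecutive terms corresponds to two saddles.

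\begin{lemma}[\textbf{A planar example}]\label{lem:plane}
There are $t>0$ and an even $w\in C_c^\infty(\R^2)$, with $w(0)=0$, such that $W_\vartheta:=\frac12(p_1^2-p_2^2)+\vartheta w$ satisfies $\det D^2W_\vartheta<0$ for $\vartheta\in[0,1]$. If $Y$ is the Legendre transform of $W_1$, then $U:=e^{t\Delta}Y$ has property {\rm(V)}, and $U_{22}<0$ at its critical points.
\end{lemma}

\begin{proof}
Let $\chi$ be an even cut-off function, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. Let $k$ be smooth, even and convex, with $k(0)=0$ and $|k'|\le1$. Set
$$w:=\kappa\chi(p)\,t^2k(u),\qquad u:=(p_1-p_2^3)/t^2.$$
Then $D^2W_\vartheta$ equals $\diag(1,-1)+O(\kappa)$ plus a nonnegative multiple of $b\otimes b$, where $b=(1,-3p_2^2)$. Fix a small absolute constant $\kappa$. On $B_{1/4}$ the first matrix is indefinite and is negative on $b^\perp$, so $\det D^2W_\vartheta<0$. Being linear outside a compact set, $\nabla W_\vartheta$ is a diffeomorphism.

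We have $\nabla Y(y)=(y_1,-y_2)+O(\kappa)$, so the critical points of $U$ satisfy $|y|\le C\kappa$. For $|y|\le1/10$, the vector $p=\nabla Y(y)$ solves
\begin{equation}\label{leg}
p_1=p_2^3+t^2u,\qquad y_1=p_1+\kappa k'(u),\qquad y_2=-p_2-3\kappa k'(u)p_2^2 .
\end{equation}
In particular $p_2=-y_2+O(y_2^2)$. As $t\to0$, the equation $U_2=0$ therefore forces $y_2=O(t)$. At such a point $|e^{t\Delta}p_2^3|\le C_0t^2$, with $C_0$ independent of $k$.

Choose an even function $e$ with $e(0)=0$, $e''\ge-1$ and $e'(\kappa/2)>C_0+1$. We require its critical points in $[0,\kappa/2]$ to be nondegenerate, with successive values
$$2,1,3,2,\dots,J+1,J$$
up to a small positive factor and an additive constant. Put $f(y_1):=36y_1^2+e(y_1)$, and choose $k$ so that $\kappa k'$ is the inverse of $f'|_{[-3\kappa/4,3\kappa/4]}$.

By \eqref{leg}, $u>C_0+1$ in a fixed neighbourhood of $\{\kappa/2\le y_1\le C\kappa,\ y_2=0\}$. Since $U_1=e^{t\Delta}p_1$, there are no critical points with $|y_1|\ge\kappa/2$.

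Near the segment $\{|y_1|\le\kappa/2,\ y_2=0\}$ we have $u=f'(y_1-p_1)$. There \eqref{leg} shows that $Y=Y^{(0)}+t^2Y^{(1)}+O(t^4)$ smoothly, with
$$Y^{(0)}=-\tfrac12y_2^2-y_1y_2^3-\tfrac92y_1^2y_2^4+O(y_2^5),\qquad Y^{(1)}(y_1,0)=f(y_1).$$
On the segment, $\Delta Y^{(0)}=-1$, $\partial_2\Delta Y^{(0)}=-6y_1$ and $\Delta^2Y^{(0)}=-108y_1^2$. Hence $U_{22}<0$ near the segment. The local maximum of $U$ in the variable $y_2$ equals
$$-t+t^2\big(18y_1^2-54y_1^2+f(y_1)\big)+O(t^3)=-t+t^2e(y_1)+O(t^3)$$
in $C^2$. The assertion follows for small $t$.
\end{proof}

Additional variables allow us to realize this example as an output.

\begin{lemma}\label{lem:lift}
There are $d$, a pulse, and matrices $Q_\pm=\diag(\pm q_1,q_2,\dots,q_d)$, with $q_i>0$, such that:
\begin{itemize}
\item[(a)] the output of $Q_-$ has property {\rm(V)}, and its Hessians at critical points have the form $H\oplus cI$, where $c>0$ and $H$ is a $2\times2$ matrix with $H_{22}>0$;
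\item[(b)] the output of $Q_+$ is uniformly convex.
\end{itemize}
\end{lemma}

\begin{proof}
Write $s=(y,z)\in\R^2\times\R^D$, with dual variables $(p,\pi)$. Let $\vartheta(\tau)$ decrease from $1$ to $0$ on $[\frac12,\frac34]$, and let $\xi$ be a cut-off function equal to $1$ on $[0,1]$. Set
$$\widetilde W_\tau:=-\tfrac12(p_1^2-p_2^2)-\vartheta(\tau)\xi(|\pi|/R_1)w(p)+\tfrac12|\pi|^2 .$$
Fix $R_1$ large, independently of $D$. Then $D^2\widetilde W_\tau$ is almost block diagonal, hence invertible. The Legendre transform $\widetilde Y$ is a function of $(\tau,y,|z|)$ that does not depend on $D$. It equals $\frac12(y_2^2-y_1^2+|z|^2)$ for $\tau=\frac34$, and also outside a compact set. It equals $-Y(y)+\frac12|z|^2$ for $\tau=\frac12$ and $|z|\le1$.

Define
$$G:=\widetilde W_\tau+\tfrac A2|p|^2\quad\text{for }\tau\in[\tfrac12,\tfrac34],\qquad G:=t|p|^2+D^{-2}|\pi|^2\quad\text{otherwise},$$
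where $A$, independent of $D$, is so large that $D^2G\ge\frac12$ in the first range. In that range $\div DG(\nabla\widetilde Y)=D+2+A\Delta_y\widetilde Y$. So $\widetilde Y-(D+2)\tau$ solves \eqref{par} up to a bounded error with fixed compact support.

Adding $C_1D^{-1}(1+|z|^2)^{-1/2}$ changes the term $\frac{D-1}{|z|}\partial_{|\pi|}G$ by at most $-\frac14C_1(1+|z|^2)^{-3/2}$, and the other terms by $O(C_1/D)$. For suitable $C_1,C_2$, the functions
$$\widetilde Y-(D+2)\tau\pm D^{-1}\big(C_1(1+|z|^2)^{-1/2}+C_2(1-\tau)\big)$$
are therefore a supersolution and a subsolution.

Consider the solution that starts from $\frac12(y_2^2-y_1^2+|z|^2)$. At $\tau=\frac12$ it is within $C/D$ of $\widetilde Y$, up to a constant. The remaining evolution is $e^{t\Delta_y}e^{D^{-2}\Delta_z}$. Hence, up to constants, its restriction to $\{\tau=0,\ z=0\}$ tends to $-U$ uniformly in $C^2$ as $D\to\infty$.

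Fix $D$ large, and smooth $G$ in $\tau$ near the two jumps. The solution is radial in $z$. Its derivative in $z_1$ solves the linearized equation, so it is positive for $z_1>0$, with positive normal derivative on $\{z_1=0\}$. Thus all critical points lie on $\{z=0\}$, and $c>0$. A diagonal change of variables turns $G$ into a pulse, and (a) follows.

To prove (b), let $W$ be the Legendre transform of $Y^{Q_+}$, as long as $H:=D^2Y^{Q_+}$ is uniformly positive. Then $-W_\tau=-\tr(D_p^2G\,(D^2W)^{-1})$. Differentiate twice in a unit direction $e$, and put $Z:=H^{1/2}D^2W_eH$. Since $H$ is bounded,
$$-\partial_\tau W_{ee}-\tr(HD_p^2GH\,D^2W_{ee})\le-c|Z|^2+C|Z|+C\le C.$$
By the maximum principle $D^2W$ stays bounded, so $H$ cannot degenerate.
\end{proof}

We now restore the shape of each critical point.

\begin{proposition}[\textbf{Splitting pulse}]\label{prop:pulse}
There are a pulse $G$, a number $\alpha\in(0,\frac1{16})$, and disjoint closed balls $\cQ_\pm$ of invertible matrices centred at $Q_\pm$, such that:
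\begin{itemize}
\item[(a)] outputs of $\cQ_-$ have property {\rm(V)}, with a common progression, and outputs of $\cQ_+$ have exactly one critical point;
\item[(b)] for each critical point $s^\iota(Q)$, the matrix $T^\iota(Q):=\alpha^{-1}D^2Y^Q(0,s^\iota(Q))$ lies in the interior of $\cQ_-$ if the point is a saddle, and in the interior of $\cQ_+$ otherwise;
\item[(c)] $|DT^\iota|\le\frac14$ and $|T^\iota(Q)Q^{-1}|\le2$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: composition.} Let $G_1$ be a pulse whose outputs, for $Q$ in a compact set, have only nondegenerate critical points. Let $G_2$ be a pulse such that the output of each resulting Hessian $H$ has the origin as its only critical point, with invertible Hessian $T_2(H)$. Replace $G_1$ by $\rho^2G_2(\tau/\rho^2,p/\rho)$ for $\tau<\rho^2$, and let $\rho\to0$.

The second and higher derivatives of the solution are bounded at $\tau=\rho^2$. Quadratic barriers and interior estimates give scale invariant bounds afterwards. In particular the gradient of the output changes by $O(\rho)$.

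Rescale parabolically around a critical point. The data at the new time $1$ tend to $\Pi_H$ locally smoothly in $(s,Q)$. Together with their $Q$-derivatives, they grow at most quadratically, uniformly in $\rho$. So the rescaled solutions and their $Q$-derivatives converge to those for $G_2$. Consequently the number of critical points is unchanged, their values converge, and their Hessians tend to $T_2(H)$ in $C^1$ with respect to $Q$.

{\it Step 2: weak pulses.} Take $G_2=\frac12|p|^2-\epsilon b(\tau)g(p)$, where $\int b=1$ and $g$ is $\frac1{24}\sum c_ip_i^4$, cut off at a large radius. Linearization gives
$$Y^Q(0,\cdot)=\Pi_Q(0,\cdot)-\epsilon\int b(\tau)\,e^{\tau\Delta}\big[\tr(D^2g(Qs)Q)\big]\,d\tau+O(\epsilon^2).$$
Hence $T_2(Q)^{-1}=Q^{-1}+\epsilon\diag(c_iQ_{ii})+\epsilon\,o(1)+O(\epsilon^2)$, locally in $C^1$. Here $o(1)$ refers to the cut-off radius tending to infinity. This is Euler's scheme for
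\begin{equation}\label{ode}
\dot V=\diag\big(c_i(V^{-1})_{ii}\big),\qquad V=Q^{-1}.
\end{equation}
By Step 1, we can apply any finite time map of \eqref{ode} to the Hessians, with arbitrarily small error in $C^1$.

{\it Step 3: convergence.} Start from Lemma \ref{lem:lift}. At its saddles $V_{11}<0$, and the $2\times2$ block of $V$ has negative determinant. First take $c_2=1$ and all other $c_i=0$. Then $V_{22}\to+\infty$, so after a finite time $V_{11}<0<V_{22}$. Positive definite matrices remain positive definite.

Next take $c_i=q_i^{-2}$. For both types of matrices, the off-diagonal entries are constant and each $|V_{ii}|$ increases to infinity. Hence $\widehat V:=V/\sqrt{1+2t}$ tends to $Q_\pm^{-1}$. In logarithmic time, $\widehat V'=-\widehat V+\diag(c_i(\widehat V^{-1})_{ii})$. The equilibria $Q_\pm^{-1}$ are sinks, with eigenvalues $-1$ and $-2$.

Choose $\cQ_\pm$ so small that (a) holds and all the Hessians lie in the basins of these sinks. Then take $t$ large and $\alpha:=(1+2t)^{-1/2}$.
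\end{proof}

\section{A model equation on the cylinder}\label{sec:model}

Fix $\mathfrak d>0$ and the pulse of Proposition \ref{prop:pulse}. Choose $c_0>0$ so that $G=|p|^2/2$ for $\tau\le c_0^2$. Set
$$\beta:=n-2\Gamma,\quad \lambda:=\alpha^{-1/(\Gamma-1)},\quad \Lambda:=\lambda^{1+\Gamma}=\lambda^2/\alpha,\quad L:=\lambda^{1/100},\quad R:=2\alpha^{-20},\quad\theta:=8/J.$$
Thus $L$ is exponentially large in $m$, and $(R/2)^{2-\beta}\le\lambda^{-10}$. Let $k_1$ be the least integer with $\Lambda\theta^{k_1}\le\frac18$, and put
$$k:=k_1+\lfloor\mathfrak d\log\lambda/\log J\rfloor,\qquad K:=kd,\qquad N:=2m+K.$$
In this section $C$ and $c$ do not depend on $m$, and $o(1)$ refers to $m\to\infty$. Notice that $N\le Cm$.

Let $G^\sharp(r,p):=G(r^2,p)$ for $\lambda^{-1}\le r\le1$, and extend it by $G^\sharp(r/\lambda,p)=\lambda^{-2\Gamma}G^\sharp(r,\lambda^\Gamma p)$. With $\tau=r^2$, consider
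\begin{equation}\label{block}
\cA Y+\div D_pG^\sharp(r,\nabla Y)=0,\qquad \cA:=\frac1{2\beta}\Big(\partial_r^2+\frac{\beta-1}r\partial_r\Big)=\partial_\tau+\frac{2\tau}\beta\partial_\tau^2 .
\end{equation}
This equation is invariant under $Y\mapsto\Lambda Y(\cdot/\lambda)$.

\subsection{Two linear estimates}

\begin{lemma}[\textbf{Localization}]\label{lem:loc}
Let $O\subset\R^{K'}$ be open, with $K'\le K$ and diameter at most $\lambda^2$. Let $0\le r_1<r_2\le2R$. Suppose that $Z$ is a bounded solution of $\cA Z+\div(A\nabla Z)=f$ in $(r_1,r_2)\times O$, where $c\le A\le C$ and $f=0$ for $r>1$. If $\operatorname{dist}(s,\partial O)\ge L^{3/4}$, then
$$|Z(r,s)|\le\sup_{r=r_2}|Z|+2\sup|f|+\big((r_1/r)^{\beta-2}+e^{-\sqrt L}\big)\sup|Z|.$$
\end{lemma}

\begin{proof}
There is a function $\psi(r)\in[0,2]$ with $\cA\psi=-\mathbf 1_{\{r<1\}}$, and $\cA r^{2-\beta}=0$. Subtract from $\pm Z$ the supersolution $\sup_{r=r_2}|Z|+\psi\sup|f|+(r_1/r)^{\beta-2}\sup|Z|$. The positive part $z$ of the difference, extended by zero, is a subsolution for the weight $r^{\beta-1}$.

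The inequalities of Caccioppoli and Hardy give $\int z^2\varphi^2\le C\int z^2|\nabla\varphi|^2$ for $\varphi\in C_c^1(O)$. So the weighted $L^2$ norm of $z$ decays like $e^{-c\operatorname{dist}(s,\partial O)}$. Moser's iteration, with the explicit Sobolev constant of \cite{CR}, turns this into a pointwise bound at the cost of a factor $\exp(m^C)$. This factor is negligible compared with $e^{cL^{3/4}}$.
\end{proof}

Applied to difference quotients, the same iteration gives $|\nabla Y|\le\exp(m^C)\sup|Y|$ for solutions of \eqref{block}. This holds down to $r=0$, at unit distance from the rest of the boundary.

Suppose now that $Z$ is bounded in $(0,c_0)\times O$ and solves $\cA Z+\Delta Z=0$ for $r>1/\lambda$. Its {\it replacement} $\overline Z$ is the bounded solution of this equation in all of $(0,c_0)\times O$, with the same boundary values on $\{r>0\}$. By the maximum principle,
\begin{equation}\label{repl}
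|Z-\overline Z|\le2(\lambda r)^{2-\beta}\sup|Z|.
\end{equation}

The $s$-derivatives of $\overline Z$ of order at most four, on $(0,c_0/2)\times B_1(s_0)$, are bounded by $(CK')^C$ times the supremum of $|\overline Z|$ on $(0,c_0)\times B_2(s_0)$. To see this, compare the odd part of $\overline Z$ across a coordinate hyperplane with the usual quadratic barrier in $s$, plus a multiple of $(r^2-r_0^2)_+^2$, and iterate. The operator $\cA$ applied to the latter function is bounded independently of $m$. Integrating $\cA\overline Z=-\Delta\overline Z$, we obtain
\begin{equation}\label{taylor}
\overline Z(r,s_0+s)=\overline Z(0,s_0)+\nabla\overline Z(0,s_0)\cdot s+\Pi_{D^2\overline Z(0,s_0)}+O\big(m^C(r+|s|)^3\sup|Z|\big).
\end{equation}

\subsection{One group of variables}
Let $\cB_\pm$ be the set of solutions of \eqref{block} in $(0,2R)\times B_L$, with $B_L\subset\R^d$, such that
$$|Y|\le L^3,\qquad |Y-\Pi_Q|\le L^{-10}\ \text{ on }\{r=R\},\quad\text{for some }Q\in\cQ_\pm .$$
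The set $\cB:=\cB_+\cup\cB_-$ is compact for local convergence. The Dirichlet problem on $(0,L^2)\times B_{L^2}$ with data $\Pi_{Q_-}$ gives an element of $\cB_-$. Indeed, its solution differs from $\Pi_{Q_-}$ by at most $CL^4r^{2-\beta}$, and Lemma \ref{lem:loc} gives the bound near the axis.

\begin{lemma}[\textbf{Passage to the next scale}]\label{lem:child}
Let $Y\in\cB$, with matrix $Q$. For each $\iota$ there are $s_\iota=s^\iota(Q)+o(1)$ and $a_\iota=Y^Q(0,s^\iota(Q))+o(1)$, continuous in $Y$, such that
$$Y_\iota:=\Lambda\big(Y(r/\lambda,s_\iota+s/\lambda)-a_\iota\big)\in\cB,$$
with matrix $T^\iota(Q)+o(1)$. If $|s_0|\le L/20$ and $\lambda|s_0-s_\iota|>L/20$ for every $\iota$, then
\begin{equation}\label{exp}
Y(r,s_0+s)=\sigma+g\cdot s+O_m(r^2+|s|^2),\qquad\text{with }g\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y^{(1)}$ vanish for $\tau\ge1$ and solve the linearization of \eqref{par} at $Y^Q$, with right hand side $-2\tau Y^Q_{\tau\tau}$. For $1/\lambda<r<R$, the function $Y^Q+Y^{(1)}/\beta$ solves \eqref{block} up to an error $O(m^{-2})$ supported in $\{r\le1\}$. By Lemma \ref{lem:loc}, it differs from $Y$ by $O(m^{-2})$ for $R/\lambda\le r\le R$ and $|s|\le L/2$.

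Near a point with $c_0\le r\le1$, use the variables $(mr,\sqrt m\,s)$. The equation becomes uniformly elliptic, and $m(Y-\text{affine})$ is bounded. Interior estimates give $|D_s^3Y|\le C\sqrt m$. By interpolation,
\begin{equation}\label{c2}
|\nabla(Y-Y^Q)|+|D_s^2(Y-Y^Q)|=o(1)\qquad\text{for }c_0\le r\le1,\ |s|\le L/3 .
\end{equation}

Let $\overline Y$ be the replacement over $B_{L/3}$. Lemma \ref{lem:loc} gives $|\overline Y-Y^Q|\le C/m$ for $|s|\le L/6$. Hence $\overline Y(0,\cdot)-Y^Q(0,\cdot)=o(1)$ in $C^3(B_{L/10})$. Define $s_\iota$ and $a_\iota$ to be the critical points and values of $\overline Y(0,\cdot)$ in this ball. Put $Q_\iota:=\alpha^{-1}D^2\overline Y(0,s_\iota)$.

By \eqref{repl} and \eqref{taylor}, $|Y_\iota-\Pi_{Q_\iota}|\le L^{-10}$ for $R\le r\le2R$ and $|s|\le2L$. Since $D_pG^\sharp(r,0)=0$, Lemma \ref{lem:loc} applies to $Y_\iota$ itself. It gives $|Y_\iota|\le CL^2$ on $(0,2R)\times B_L$.

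For $s_0$ as in the statement, $|\nabla\overline Y(0,s_0)|\ge cL/\lambda$. On $\{r=R/\lambda,\ |s-s_0|\le L^{4/5}/\lambda\}$, the vector $\nabla Y$ differs from $\nabla\overline Y(0,s_0)$ by $O(L^{4/5}/\lambda)$. Apply Lemma \ref{lem:loc} to the rescaled derivatives of $Y$. It follows that $|\nabla Y|$ is bounded below near $(0,s_0)$.

For small $r$, the gradient then lies in the region where $G^\sharp$ is quadratic. So $\cA Y+\tr(A(r)D_s^2Y)=0$ near $(0,s_0)$. All $s$-derivatives of $Y$ are therefore bounded, and \eqref{exp} follows.
\end{proof}

Iterate the lemma. Every $s_0\in\overline B_{L/20}$ either satisfies \eqref{exp}, or is the limit of the centres along an infinite sequence of choices of $\iota$. In the second case we write $s_0\in\mathcal C(Y)$. The bounds on the rescalings then give \eqref{exp} with $g=0$ and $|\sigma|\le C$, because $1+\Gamma>2$.

\subsection{Sums}
Write $s=(s_0,\dots,s_{k-1})\in(\R^d)^k$, and set
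$$\mathsf g(r,p):=2\beta\sum_i\Big(\theta^{2i}r^{-2\Gamma}G^\sharp(r,\theta^{-i}r^\Gamma p_i)-\tfrac12|p_i|^2\Big).$$
Notice that $\mathsf g(\lambda r,p)=\mathsf g(r,p)$. Our model equation on $\bC\times\R^K$ is
\begin{equation}\label{model}
\cJ v+2\beta\Delta_sv+\div_sD_p\mathsf g(r,\nabla_sv)=0 .
\end{equation}
For $\rho\in\lambda^{\mathbb Z}$, it is invariant under $v\mapsto v_{\bar s,\rho}:=\rho^{-1}v(\rho x,\bar s+\rho s)$. Put
$$\Omega:=\{r<R,\ |s_i|<L\ \forall i\},\qquad \|v\|:=\sup_\Omega r^3|v|.$$
The functions
$$u=r^{-\Gamma}\Big(\sigma+\sum_i\theta^iY_i(r,s_i)\Big),\qquad \sigma\in\R,\quad Y_i\in\cB,$$
solve \eqref{model}.

Choose one index $\iota_i$ for each $i$. Rescaling by $\lambda$ at the corresponding point gives a function of the same form, with constant
\begin{equation}\label{sigma}
\sigma'=\Lambda\Big(\sigma+\sum_i\theta^ia_{\iota_i}\Big).
\end{equation}
A {\it path} $I$ of length $j$ is a sequence of $j$ such choices. It determines a centre $s_I$ and the function $u_I:=u_{s_I,\lambda^{-j}}$. Distinct paths of length $j$ have centres at distance at least $c\lambda^{1-j}$.

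Let $\bar a$ be the midpoint of the $J$ consecutive terms in property (V), and define $\sigma_*$ by $\sigma_*=\Lambda(\sigma_*+\bar a\sum\theta^i)$. Fix $\sigma_0\le C$ larger than $|\sigma_*|+Ja$, and larger than all values of $|\sum\theta^iY_i(0,\cdot)|$ on $\prod\mathcal C(Y_i)$. Define the compact families
$$\cS:=\{u:|\sigma|\le2\sigma_0\},\qquad \cS_0:=\{u:Y_i\in\cB_-\ \forall i,\ |\sigma-\sigma_*|\le Ja/3\}.$$
A path {\it survives} if $|\sigma'|<\sigma_0$ at each of its steps.

\begin{lemma}[\textbf{Counting}]\label{lem:count}
Each $u\in\cS$ has at most $N_+:=200^{k_1}(4J)^{k-k_1+C}$ surviving paths of length one. Each $u\in\cS_0$ has at least $N_-:=(2J)^{k-k_1}$ paths of length one with $u_I\in\cS_0$ and $|\sigma'-\sigma_*|\le Ja/4$.
\end{lemma}

\begin{proof}
Fix $\iota_0,\dots,\iota_{i-1}$, where $i<k_1-C$. The later indices can vary the sum in \eqref{sigma} by at most $4Ja\theta^{i+1}=32a\theta^i$. So survival confines $a_{\iota_i}$ to an interval of length $33a$. By (V), this leaves at most $200$ choices.

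For the second assertion put $x_i:=\sigma-\sigma_*+\sum_{l<i}\theta^l(a_{\iota_l}-\bar a)$. If $|x_i|\le Ja\theta^i/3$, then (V) provides a saddle with $|x_{i+1}|\le a\theta^i=Ja\theta^{i+1}/8$. Make this choice for $i<k_1$, and choose arbitrary saddles afterwards. Then $|\sigma'-\sigma_*|=\Lambda|x_k|\le2\Lambda Ja\theta^{k_1}\le Ja/4$.
\end{proof}

As $m\to\infty$, we have $k_1/\log\lambda\to2/\log(J/8)$. Therefore, given $\mathfrak a<\mathfrak d<\mathfrak b$, we can take first $J$ and then $m$ so large that
\begin{equation}\label{dims}
\mathfrak a<\frac{\log N_-}{\log(2\lambda)}\le\frac{\log N_+}{\log(\lambda/2)}<\mathfrak b .
\end{equation}

\begin{lemma}[\textbf{Linear stability}]\label{lem:lin}
For large $m$ there are $C_m$ and $\vartheta<1$ with the following property. Let $w$ solve the linearization of \eqref{model} at $u\in\cS$, with $\|w\|\le1$. For every path $I$ of length $j$,
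$$\|w_{s_I,\lambda^{-j}}-br^{-\Gamma}-e'\cdot\nabla_su_I-e\cdot\nu-\varrho\|\le C_m\vartheta^j .$$
Here $b\in\R$, $e'\in\R^K$, $e\in\R^{2m}$ and $\varrho\in\cR$ are bounded in terms of $m$ and $j$.
\end{lemma}

\begin{proof}
Decompose $w$ by Lemma \ref{lem:axis}. The remainder decays because $\gamma_*>1$. The rotation terms decay modulo $\cR$ because their coefficients are H\"older continuous.

Consider the term $r^{-\Gamma}Z$. It satisfies
$$\cA Z+\sum_i\div_{s_i}(A_i\nabla_{s_i}Z)=0,\qquad A_i=D_p^2G^\sharp(r,\nabla Y_i).$$
Say that $Z$ has {\it size at most} $\mu$ if there is a symmetric block matrix $P=(P_{il})$ with
$$|Z|\le L^3\mu\ \text{ in }\Omega,\qquad |Z-\Pi_P|\le L^{-10}\mu\ \text{ on }\{r=R\},\qquad |P_{ii}|\le\mu,\qquad |P_{il}|\le m^{-2}\mu\ \ (i\ne l).$$
After the first rescaling, $Z$ has size at most $C_m$. It suffices to show that each further rescaling halves the size, modulo constants and derivatives of the $Y_i$. Let $\mu=1$, let $Q_i$ be the matrix of $Y_i$, and let $T_i:=T^{\iota_i}(Q_i)$.

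For $i<l$, let $Z_{il}(r,s_i,s_l)$ solve the equation on $(0,R)\times B_{L/3}^2$ with boundary values $s_i\cdot P_{il}s_l$. Let $Z_{ii}(r,s_i)$ solve it with boundary values $\Pi_{P_{ii}}$. By Lemma \ref{lem:loc},
\begin{equation}\label{pairs}
\Big|Z-\sum_{i\le l}Z_{il}\Big|\le2L^{-10}\qquad\text{if all }|s_i|\le L/6 .
\end{equation}
The corresponding solutions of the linearized parabolic equation are explicit:
$$W_{il}=\nabla Y^{Q_i}\cdot Q_i^{-1}P_{il}Q_l^{-1}\nabla Y^{Q_l},\qquad W_{ii}=\partial_QY^Q\big|_{Q_i}[P_{ii}].$$

By \eqref{c2}, for $r>1/\lambda$ the coefficients have bounded $s$-derivatives, and $W_{il}$ solves the elliptic equation up to $o(1)|P_{il}|(1+|s_i|+|s_l|)$. We use the barrier
$$|P_{il}|\big(o(1)e^{C(R^2-r^2)}(1+|s_i|^2+|s_l|^2)^2+CL^2(\lambda r)^{2-\beta}\big)$$
for $Z_{il}-W_{il}$, and then its first term for $\overline Z_{il}-W_{il}$. This gives $\overline Z_{il}(0,\cdot)-W_{il}(0,\cdot)=o(1)|P_{il}|$ in $C^2_{\rm loc}$. The replacement of the difference in \eqref{pairs} has first and second derivatives $O(L^{-9})$.

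Add all these replacements. Subtract the constant and the function $\sum e'_i\cdot\nabla\overline Y_i$, with $|e'_i|\le C$, that cancel the value and the gradient at the chosen centre. Let $\alpha P'$ be the remaining Hessian there. The subtracted functions do not affect the off-diagonal blocks. On the diagonal, they account for the motion of the critical point in $DT^{\iota_i}$. Thus
\begin{align*}
P'_{il}&=\alpha T_iQ_i^{-1}P_{il}Q_l^{-1}T_l+o(m^{-2})\qquad(i\ne l),\\
P'_{ii}&=DT^{\iota_i}(Q_i)[P_{ii}]+o(1)+O(km^{-2}).
\end{align*}
By Proposition \ref{prop:pulse}, $|P'_{il}|\le\frac12m^{-2}$ and $|P'_{ii}|\le\frac12$.

Let $Z'$ be the rescaling of $Z-\text{const}-\sum e_i'\cdot\nabla Y_i$. By \eqref{repl} and \eqref{taylor}, $|Z'-\Pi_{P'}|\le\frac12L^{-10}$ on $\{r=R,\ |s_i|\le2L\}$. Since $|Z'|\le\exp(m^C)$, Lemma \ref{lem:loc} gives $|Z'|\le\frac12L^3$ in $\Omega$. So $Z'$ has size at most $\frac12$.

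The coefficients $Z_a$ of the translations satisfy the same equation, with $\frac{n-1}r$ in place of $\frac{\beta-1}r$. This changes neither the linear estimates nor the parabolic limit. They rescale with the factor $\lambda$ instead of $\Lambda$. Define their size using $\sum g_i\cdot s_i$, with $|g_i|\le\mu$, in place of $\Pi_P$. The parabolic solutions are $Q_i^{-1}g_i\cdot\nabla Y^{Q_i}$. After subtracting a constant we obtain $g_i'=\alpha T_iQ_i^{-1}g_i+o(1)$, so the size is again halved.
\end{proof}

From now on $m$ is fixed, and constants may depend on it.

\section{Minimizers close to the cylinder}\label{sec:norm}

For small $\eps>0$ take the objects of Proposition \ref{prop:rot}, and put $F_M:=F\circ\Theta^{-1}$. The function $H_\Psi F_M$ vanishes on $M$ and is a small $C^1$ perturbation of $H_{|\cdot|}F$. Hence $H_\Psi F_M=h_MF_M/r^5$ with $h_M\ge c>0$. We redefine $\|v\|:=\sup_\Omega|\nabla F_M||v|$, which changes the norm by a factor $1+O(\eps)$.

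Let $\xi$ be a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
$$\mathsf g_\eps(r,p):=\xi(\eps\log|p|)\,\mathsf g(r,p),\qquad \chi(\nu):=1-\xi\big(|\zeta(\nu)|/(2\eps|\nu|^2)\big).$$
For $(\nu,\pi)\in\R^{2m}\times\R^K$ and $\delta>0$, define
\begin{equation}\label{norm}
\Psi_{\eps,\delta}:=\sqrt{|\nu|^2+2\beta|\pi|^2}+\xi\Big(\frac{|\pi|}{|\nu|}\Big)\big(\Psi(\nu)-|\nu|\big)+\delta^2|\nu|\chi(\nu)\,\mathsf g_\eps\Big(\mathsf r(\nu),\frac\pi{\delta|\nu|}\Big).
\end{equation}
This function is smooth and even. We always take $\delta$ so small that $C_\eps\delta^{1/4}\le\eps$, for the constants $C_\eps$ below.

On the unit sphere, the last term of \eqref{norm} is supported in $|\pi|\le C_\eps\delta$. Its second derivatives in $\nu\nu$ are $O(C_\eps\delta^2)$, and those in $\nu\pi$ are $O(C_\eps\delta)$. On its support, $D^2_\pi\Psi_{\eps,\delta}$ is a convex combination of $2\beta I$ and $2\beta I+D_p^2\mathsf g$, up to $O(\eps)$. So $\Psi_{\eps,\delta}$ is the dual of an elliptic norm, with ellipticity bounds independent of $\eps$ and $\delta$.

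\begin{definition}[\textbf{Admissible norms}]
An elliptic norm $\Phi$ is {\it admissible} if $\|\Phi^o-\Psi_{\eps,\delta}\|_{C^2(\mathbb S^{N-1})}\le\delta^2$. We also allow $\eps=\delta=0$. Then $M=\bC$, and the norm is Euclidean after a dilation of $s$.
\end{definition}

For $\rho\in\lambda^{\mathbb Z}$, let $E_{\bar s,\rho}$ be the image of $E$ under $(x,s)\mapsto\rho^{-1}(e^{-i\omega\log\rho}x,s-\bar s)$. This operation preserves $M\times\R^K$ and the class of minimizers for admissible norms.

Our basic barrier is the following. For a small constant $c$, at a point where $F_M=t(s)\ne0$,
\begin{equation}\label{barrier}
r|\nabla t|+r^2|D^2t|\le c|t|,\quad |t|\ge\delta^{3/2}r^4\qquad\Longrightarrow\qquad t\,H_{\Phi^o}(F_M-t)>0 .
\end{equation}
Indeed, $|t|\le Cr^4$, and $H_{\Phi^o}(F_M-t)$ differs from $h_Mt/r^5$ by at most $Cr^{-3}|D^2t|+Cr^{-7}|\nabla t|^2+C_\eps\delta^2r^{-1}$.

Given $v$ on $M\times\R^K$, let $\widehat v$ be the extension of $|\nabla F_M|v$ to $\R^N$ defined as follows. We compose with a fixed homogeneous retraction onto $\bC$ that preserves $r$, multiply by a zero-homogeneous cut-off function, and transport by $\Theta$. We say that $E$ is {\it $(\mu,\eta)$-close to $v$} if, in $\Omega$,
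$$\{F_M<\mu(\widehat v-\eta)\}\subseteq E\subseteq\{F_M\le\mu(\widehat v+\eta)\}.$$
Two further equations will occur:
\begin{gather}
\cJ_Mv+2\beta\Delta_sv+\chi(\nu_M)\div_sD_p\mathsf g_\eps(r,\nabla_sv)=0,\label{eps}\\
\cJ v+\tr(A(r)D_s^2v)=0.\label{lin}
\end{gather}
Here $\cJ_M$ is the $\Psi$-Jacobi operator of $M$, and $A$ has the ellipticity bounds of \eqref{model}.

\begin{lemma}[\textbf{Compactness}]\label{lem:comp}
The following assertions hold along subsequences.
\begin{itemize}
\item[(a)] Let $b_hv_h$ solve \eqref{eps}, with $\eps_h\to0$ and $\|v_h\|\le C$. Then $r^3(v_h-v)\to0$ locally uniformly in $\Omega$. The limit $v$ solves \eqref{model} if $b_h=1$, and an equation \eqref{lin} if $b_h\to\infty$.
\item[(b)] Let $E_h$ be minimizers in $\Omega$ for admissible norms, $(\mu_h,C)$-close to $0$, with $\mu_h\to0$. Assume that either $\eps$ is fixed and $\mu_h=\delta_h$, or $\eps_h+\delta_h/\mu_h\to0$. Then $F_M/\mu_h-\widehat v\to0$ on $\partial E_h$, locally uniformly in $\Omega$. The limit $v$ solves \eqref{eps} in the first case, and an equation \eqref{lin} in the second.
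\end{itemize}
\end{lemma}

\begin{proof}
Every solution of these equations with $\|v\|\le C$ satisfies $|v|\le Cr^{-2}$ locally. To see this, write the equation in nondivergence form, compare with $\epsilon r^{-4}+C'r^{-2}+C|s-\bar s|^2r^{-3}$, and let $\epsilon\to0$.

Away from the axis, the estimates of Caccioppoli and De Giorgi give compactness. Uniform monotonicity of the fluxes gives strong convergence of the gradients. The fluxes converge almost everywhere, because $\chi\to1$ almost everywhere on $\bC$. If $b_h\to\infty$, then $b_h^{-1}D_p\mathsf g_{\eps_h}(r,b_hp)$ subconverges to a linear function of $p$, since $G$ is quadratic for large $p$. This proves (a).

In (b), property (P2) shows that, away from the axis, $\partial E_h$ is the normal graph of a function $\mu_hv_h$ with small gradient and $|v_h|\le Cr^{-3}$. Since $M\times\R^K$ is $\Psi_{\eps,\delta}$-stationary, $v_h$ solves a uniformly elliptic equation in divergence form, with terms bounded by $C(|v_h|+|\nabla v_h|)+o(1)$. The last term of \eqref{norm} contributes $O(C_\eps\delta^2)=o(\mu_h)$ to the $x$-component of the flux, and $\delta\chi D_p\mathsf g_\eps$ to the $s$-component. By Proposition \ref{prop:rot}(c), $v_h$ converges as above to a solution of the stated equation.

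It remains to treat a tube $\{r\le r_0\}$, with $r_0$ small. Maximize $F_M/\mu_h-C|s-\bar s|^2$ over the part of $\overline{E_h}$ in the tube near $\bar s$. Take $C$ so large that the lateral boundary is excluded. If the maximum exceeds $r_0$, then by \eqref{barrier} and (P3) it is attained on $\{r=r_0\}$. There it is at most $Cr_0+o(1)$. The complement is treated in the same way.
\end{proof}

\begin{proposition}[\textbf{Nonlinear stability}]\label{prop:stab}
There is $j\ge1$ such that the following holds for every small $\eta>0$ and every $\eps<\eps_0(\eta)$. Let $v$ solve \eqref{eps}, with $\|v-u\|\le\eta$ and $u\in\cS$. Then, for each path $I$ of length $j$,
$$\|(v-e\cdot\nu_M)_{\bar s,\lambda^{-j}}-u_I-br^{-\Gamma}-\varrho\|\le\tfrac34\eta$$
for some $e,\bar s,b$ and $\varrho\in\cV$ with $|e|+|\bar s-s_I|+|b|+\|\varrho\|\le C\eta$.
\end{proposition}

\begin{proof}
Choose $j$ with $C_m\vartheta^j\le\frac14$. We first prove the statement for \eqref{model}, with $\cR$ in place of $\cV$ and $\frac12\eta$ in place of $\frac34\eta$.

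Suppose that it fails for $v_h,u_h$ and $\eta_h\to0$, and let $u_h\to u$. The quotients $w_h:=(v_h-u_h)/\eta_h$ subconverge to a solution $w$ of the linearization at $u$. By Lemma \ref{lem:axis}, $r^3(w_h-w)\to0$ locally uniformly. Apply Lemma \ref{lem:lin} to $w$, and remove the term $e'\cdot\nabla_su_I$ by shifting the centre by $-\eta_h\lambda^{-j}e'$. The resulting error is at most $\frac14\eta_h+o(\eta_h)$, a contradiction.

For fixed $\eta$, the statement for \eqref{eps} now follows from Lemma \ref{lem:comp}(a).
\end{proof}

\section{Regular points}\label{sec:reg}

The aim of this section is to show that a minimizer is smooth wherever a term $r^{-\Gamma}(\sigma+g\cdot s)$ dominates. For $l=\sigma+g\cdot s$ put $|l|:=|\sigma|+|g|$.

We say that $E$ is {\it tilted with data $(\mu,l,\eta)$} if $|l|=1$ and $E$ is $(\mu,\eta)$-close to $r^{-\Gamma}l$. A function $v$ is tilted with these data if $\|v/\mu-r^{-\Gamma}l\|\le\eta$.

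\begin{lemma}\label{lem:tilt}
There is $\rho\in\lambda^{-\mathbb N}$ such that the following holds for small $\eta_1$. Let $E$ be a minimizer for an admissible norm, tilted with data $(\mu,l,\eta)$ and $\eta\le\eta_1$. Then $E_{0,\rho}$ is tilted with data $(\mu',l',\eta')$, where
\begin{equation}\label{data}
\mu'l'(s)=\rho^{-1-\Gamma}\mu\,\tilde l(\rho s),\qquad |\tilde l-l|\le C\eta+o(1),\qquad \eta'\le\tfrac12\eta+o(1),\qquad 2\mu\le\mu'\le C\mu .
\end{equation}
Here $o(1)\to0$ as $\eps+\mu+\delta/\mu\to0$. The same holds for solutions of \eqref{eps}, as $\eps+1/\mu\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:comp}, it suffices to consider a solution $v=r^{-\Gamma}l+w$ of \eqref{lin} with $\|w\|\le\eta$. The function $w$ and its $s$-derivatives are solutions too. So Lemma \ref{lem:axis} gives
$$v=r^{-\Gamma}\tilde l+O\big(\eta\,[1+r^{-\Gamma}(r^2+|s|^2)]\big).$$
After rescaling, the first term has amplitude at least $\frac12\rho^{-\Gamma}$, and the error has norm at most $C\eta/\rho$. Since $\Gamma>1$, we can fix $\rho$ small.
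\end{proof}

We fix $\eta_1$ and then $\mu_0$, both small. For small $\eps$ and $\delta/\mu$, the lemma can be iterated, with $\eta'\le\frac34\eta_1$, as long as $\mu\le\mu_0$.

Let $E$ be an entire minimizer for $\eps=\delta=0$. A {\it chain} at $\bar s$ is a sequence of data for the sets $E_{\bar s,\rho^{-i}}$, $i\ge i_0$, related by \eqref{data}, with errors at most $\eta_1$ and $\mu_0/C\le\mu_{i_0}\le\mu_0$. We call $\rho^{-i_0}$ its {\it last scale}.

We need two results on the Euclidean perimeter, for an entire minimizer $E$.
\begin{itemize}
\item[(E1)] If $\partial E$ has tangent cone $\bC\times\R^K$ at infinity and lies on one side of it, then it is either this cone or $\mathcal L_0\times\R^K$, where $\mathcal L_0$ is a leaf of the Hardt--Simon foliation \cite{ES,Si87}.
\item[(E2)] The regular part of $\partial E$ is connected, and a nonzero, nonnegative, superharmonic function on it is locally bounded below by a positive constant \cite{BG}. Hence, if $\nu_E\cdot e\le0$ and $\nu_E\cdot e\not\equiv0$, then $\partial E$ is locally a Lipschitz graph. It is therefore smooth, with $\nu_E\cdot e<0$.
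\end{itemize}

The second fundamental form of a leaf satisfies $r^2|\II|^2\le4m$. Indeed, write the leaf as $|x'|=f(t)$, where $t=|x''|$ and $f>t$. Then $z:=ff'/t$ satisfies $z(0)=1-\frac1m$ and
$$tz'=f'^2-z+(m-1)(1+f'^2)(1-z).$$
So $1-\frac1m\le z\le1$, and all principal curvatures are at most $1/f\le\sqrt2/r$ in absolute value.

\begin{proposition}[\textbf{Smoothness of entire limits}]\label{prop:entire}
An entire Euclidean minimizer that has a chain at $0$ is smooth.
\end{proposition}

\begin{proof}
Say that a scale is of {\it constant type} if $|\sigma|\ge|g|$, and of {\it linear type} otherwise. By \eqref{data}, constant type is inherited by smaller scales. Moreover, as $i\to\infty$, we have $\eta_i\to0$, and either $g_i\to0$ or $\sigma_i\to0$. Iterating from large scales, we obtain a chain at every $\bar s$.

{\it Step 1: chains of constant type.} Suppose that all scales of a chain have constant type, say with $\sigma<0$. Then $r=o(|(x,s)|)$ at infinity on $\overline E\cap\{F>0\}$. If this set were nonempty, $F/(T^2+|s|^2)^3$ would attain a positive maximum on $\overline E$. For large $T$ this contradicts \eqref{barrier} and (P3). So, by (E1), $\partial E$ is a leaf times $\R^K$.

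Call $X=(x,\bar s)\in\partial E$ {\it bad} if it is singular or if $r^2|\II|^2>5m$ at $X$. By (P2), $|x|$ is at most a constant times the last scale of the chain at $\bar s$. The number of scales of constant type in this chain is bounded, uniformly over bad points. Otherwise the rescalings at the last scale would converge smoothly to a leaf times $\R^K$, which is impossible at bad points. We may assume that bad points exist, so that large scales have linear type.

{\it Step 2: the direction of $g$.} Consider one scale, rescaled to unit size. On $\{r\ge\mu^{1/8}\}$, the boundary is the graph of a function $v$ with
$$|v|+r|\nabla v|+r^2|D^2v|\le C\mu r^{-3},\qquad |(\cJ+2\beta\Delta_s)v|\le C\mu^2r^{-9}.$$
Cut $v$ off at $r\sim\mu^{1/8}$. Since $n$ is large, the result is a Jacobi field up to an error $O(\mu^2)$ in $L^2$.

For a Jacobi field, the coefficient of $r^{-\Gamma}s$ is given by a mean value formula at any radius. Namely, one integrates against $r^{-\Gamma}s$ times a radial cut-off function, and normalizes. Let $\mathbf g_i$ be this mean value for $v$ at scale $\rho^{-i}$, in the original units. At scales of linear type,
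$$\mathbf g_i=\rho^{-i\Gamma}\mu_i\big(g_i+O(\eta_i+\mu_i)\big),\qquad |\mathbf g_{i-1}-\mathbf g_i|\le C\mu_i|\mathbf g_i|.$$
Since $\sum\mu_i<\infty$, the vectors $\mathbf g_i$ converge to some $e\ne0$, with $|\mathbf g_i-e|\le C\mu_i|e|$. The limit does not depend on the centre, because $\eta_i\to0$.

Put $f:=(\nu_E\cdot e)_+$. We draw two conclusions. First, $r=o(|X|)$ at infinity on the support of $f$. Second, within bounded distance from every bad point there is a uniformly smooth piece of $\partial E$ on which $\nu_E\cdot e\le-c$. For the latter, use Step 1 and a scale of linear type whose amplitude is comparable to a small fixed number.

{\it Step 3: an inequality near bad points.} By stability, there is a positive Jacobi field $w$ on the regular part of $\partial E$. We claim that, for some $C$ and all bad points $X$,
\begin{equation}\label{gain}
\int_{B_1(X)}|\II|^2f^2\le C\int_{B_C(X)}w^2|\nabla(f/w)|^2,
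\end{equation}
where the integrals are over $\partial E$.

Suppose that \eqref{gain} fails with $C=h$ at points $X_h$. The left side is bounded, by stability, so the integral on the right tends to zero. A subsequence of $E-X_h$ converges to a minimizer $E_\infty$. After normalization, $w$ converges on its connected regular part, by Harnack's inequality. In the limit $f/w$ is constant, and this constant is zero by Step 2. By (E2), $E_\infty$ is smooth with $\nu\cdot e<0$. Hence $f=0$ on $B_1(X_h)$ for large $h$, a contradiction.

{\it Step 4: conclusion.} The singular set has zero capacity, and $f$ solves the Jacobi equation where it is positive. So, for Lipschitz $\varphi$ with compact support,
$$\int w^2|\nabla(\varphi f/w)|^2\le\int\big(|\nabla(\varphi f)|^2-|\II|^2\varphi^2f^2\big)=\int f^2|\nabla\varphi|^2 .$$
The tangential divergence of $(x,0)/r^2$ is at least $(2m-3)/r^2$. This gives Hardy's inequality on $\partial E$, with constant $(2m-3)^2/4\ge10m$.

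Away from bad points, $|\II|^2\le5m/r^2$. Cover the bad points by unit balls with bounded overlap, and use \eqref{gain}. For large $T$ we obtain
$$\int_{B_T}\frac{f^2}{r^2}\le\frac C{T^2}\int_{B_{8T}}f^2 .$$
By Step 2, $\int_{B_T}f^2\le o(1)\int_{B_{8T}}f^2$ as $T\to\infty$. These integrals grow at most polynomially, so $f\equiv0$. Now (E2) applies.
\end{proof}

\begin{corollary}[\textbf{Regularity criterion}]\label{cor:reg}
There is $c_1>0$ with the following property. Let $E$ be a minimizer for an admissible norm, tilted with data $(\mu,l,\eta_1)$, where $\eps+\mu+\delta/\mu<c_1$. Then $E$ has no singular point $(x,0)$ with $|x|\le1$.
\end{corollary}

\begin{proof}
Take a sequence of counterexamples with $c_1\to0$. Iterate Lemma \ref{lem:tilt} up to the last scale with amplitude at most $\mu_0$. At each step the singular point satisfies $r\le C\mu^{1/4}\le\rho$, by (P2), so it remains in $\{r\le1\}$. The number of steps tends to infinity. The final rescalings therefore converge to an entire Euclidean minimizer with a chain. This limit is smooth, which contradicts (P2).
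\end{proof}

\section{Fractal singular sets}\label{sec:main}

Let $j$ be as in Proposition \ref{prop:stab}, and put $W:=\{r\le1,\ |s_i|\le L/20\ \forall i\}$. Choose a closed ball $\mathcal D\subset\cV_0$, centred at $0$ and depending on $\eps$. We take it so large that $\lambda^j\varrho(\cdot/\lambda^j)+\varrho'\in\mathcal D$ whenever $\varrho\in\mathcal D$ and $\varrho'$ is the $\cV_0$-component of an element of $\cV$ of norm at most one.

We say that $E$ is {\it modelled on $u\in\cS$} if it is a minimizer in $\Omega$ for an admissible norm, and is $(\delta,\eta)$-close to $u+\varrho$ for some $\varrho\in\mathcal D$.

\begin{proposition}[\textbf{Inductive step}]\label{prop:step}
Choose $\eta,\eps,\delta>0$ sufficiently small, in this order. If $E$ is modelled on $u\in\cS$, there are at most $N_+^j$ similarities $T_I$, with ratios in $[\frac12\lambda^j,2\lambda^j]$, such that:
\begin{itemize}
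\item[(a)] the cells $T_I^{-1}\overline\Omega$ lie in $\frac12W$, at mutual distance at least $\lambda^{-j}$;
\item[(b)] each $T_IE$ is modelled on an element of $\cS$, even with $\frac78\eta$ in place of $\eta$;
\item[(c)] if $u\in\cS_0$, at least $N_-^j$ of the sets $T_IE$ are modelled on elements of $\cS_0$;
\item[(d)] $\Sigma(E)\cap W\subseteq\bigcup_IT_I^{-1}W$.
\end{itemize}
\end{proposition}

\begin{proof}
We first record a property of the model. Let $u\in\cS$ and $(0,\bar s)\in W$. Suppose that $(0,\lambda^j(\bar s-s_I))\notin\frac12W$ for every surviving path $I$ of length $j$. Then either some $\bar s_i$ lies outside $\mathcal C(Y_i)$, or $(r^\Gamma u)(0,\bar s)\ne0$, by the choice of $\sigma_0$. The same holds for limits of such pairs $(u,\bar s)$. By \eqref{exp},
$$r^\Gamma u(r,\bar s+s)=l(s)+O(r^2+|s|^2),\qquad l\ne0 .$$
So some rescaling of $u$ at $\bar s$ is tilted, with arbitrarily large amplitude and error at most $\eta_1/4$. By compactness, finitely many rescaling factors suffice for all such pairs.

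Now take $\eta$ and $\eps$ small, and let $v$ solve \eqref{eps} with $\|v-u\|\le\eta$. Then Lemma \ref{lem:tilt} can be iterated indefinitely for $v$ at $\bar s$. We obtain the following.
\begin{itemize}
\item[$(*)$] At each such $\bar s$, there are rescalings of $v$ that are tilted with error $\frac34\eta_1$ and amplitude tending to infinity.
\end{itemize}

Suppose that the proposition fails for sets $E_h$, with $\delta_h\to0$. Let $u_h\to u$ and $\varrho_h\to\varrho$ be their models. By Lemma \ref{lem:comp}(b), the sets $E_h$ have a limit function $v+\varrho$, with $\|v-u\|\le\eta$. Since $\varrho$ is a Jacobi field independent of $s$, the function $v$ solves \eqref{eps}.

For each surviving path $I$ of $u$, Proposition \ref{prop:stab} provides $e$, $\bar s$, $b$ and an element $c'x\cdot\nu_M+\varrho'$ of $\cV$. Let $T_I$ be the translation by $-\delta_h(e,0)$, followed by the rescaling at $\bar s$ with factor $\lambda^j$, followed by the dilation by $1-c'\delta_h$. The limit function of $T_IE_h$ is within $\frac34\eta$ of
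$$u_I+br^{-\Gamma}+\lambda^j\varrho(\cdot/\lambda^j)+\varrho' .$$
Since $|b|\le C\eta$, Lemma \ref{lem:count} and the separation of the centres give (a), (b) and (c) for large $h$.

If (d) fails, there are singular points $(x_h,s_h)\in W$ outside all the sets $T_I^{-1}W$. By (P2), they subconverge to a point $(0,\bar s)$, to which $(*)$ applies. The rescalings of $\varrho$ stay bounded. So, for a suitable fixed $\rho'$, the function $(v+\varrho)_{\bar s,\rho'}$ is tilted with error $\frac78\eta_1$ and amplitude $A>4/c_1$. For large $h$, the set $(E_h)_{s_h,\rho'}$ is then tilted with error $\eta_1$ and amplitude $A\delta_h$. This contradicts Corollary \ref{cor:reg}, provided that $\eps<c_1/4$.
\end{proof}

\begin{lemma}[\textbf{Existence}]\label{lem:exist}
For small $\eps$ and $\delta$, every admissible norm has a minimizer in a ball $B'\supset\overline\Omega$ that is modelled on an element of $\cS_0$.
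\end{lemma}

\begin{proof}
Let $u\in\cS_0$ have $\sigma=\sigma_*$, with all $Y_i$ equal to the solution on $(0,L^2)\times B_{L^2}$ from Section \ref{sec:model}. Then $u$ is defined on $2B'$, for a suitable ball $B'$. Let $\kappa:=\eta/100$, and choose $r_0$ with $r^3|u|\le\kappa/4$ for $r\le2r_0$.

Let $u_\eps$ solve \eqref{eps} in $2B'\cap\{r>r_0/2\}$, with boundary values $u$. The corresponding energy is uniformly convex by Hardy's inequality. Hence $u_\eps$ exists and tends to $u$ locally uniformly. On $\frac32B'$ choose a continuous function $U$ that equals $\widehat{u_\eps}$ for $r\ge r_0$ and satisfies $|U|\le\kappa$ for $r\le2r_0$. Let $E$ minimize $P_\Phi(\cdot,\frac32B')$ among sets equal to $\{F_M<\delta U\}$ outside $B'$. Put
$$t:=\sup_{\overline E\cap\{r\ge r_0\}}\frac{F_M/\delta-U}{1+r_0/r}.$$

Property (P3) also holds on $\partial B'$, for barriers that strictly enclose the exterior datum. Comparison with the level sets of $F_M$, using \eqref{barrier}, shows that $t$ is bounded independently of $\delta$. It also gives $F_M/\delta\le\kappa+\frac32t$ on $E\cap\{r\le2r_0\}$.

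If $t>4\kappa$, the supremum is therefore attained at a point of $\overline{B'}$ with $r>r_0$. But $u_\eps+t(1+r_0/r)/|\nabla F_M|$ is a strict supersolution of \eqref{eps}. For small $\delta$ this contradicts (P3). So $t\le4\kappa$. The same argument for the complement shows that $E$ is $(\delta,\eta/2)$-close to $u$.
\end{proof}

We can now prove our main result.

\begin{theorem}[\textbf{Fractal singular sets}]\label{thm:main}
Let $0\le\mathfrak a<\mathfrak b$. There are $N$, an elliptic norm $\Phi$ on $\R^N$ that is real-analytic away from the origin, and a minimizer $E$ of $P_\Phi$ in $\R^N$, with the following properties.
\begin{itemize}
\item[(a)] The set $\Sigma(E)$ is totally disconnected, and $\mathfrak a<\dim\Sigma(E)<\mathfrak b$.
\item[(b)] There are balls $B\Subset B'$ and $\kappa>0$ such that the following holds. Let $\widetilde\Phi$ be an elliptic norm and $\widetilde E$ a minimizer of $P_{\widetilde\Phi}$ in $B'$, with
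$$\|\widetilde\Phi^o-\Phi^o\|_{C^2(\mathbb S^{N-1})}+|(\widetilde E\Delta E)\cap B'|<\kappa .$$
Then $\Sigma(\widetilde E)\cap B$ is compact and totally disconnected, and its dimension lies in $(\mathfrak a,\mathfrak b)$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix the parameters so that \eqref{dims}, Proposition \ref{prop:step} and Lemma \ref{lem:exist} hold. Let $E_0$ be modelled on an element of $\cS_0$, and iterate Proposition \ref{prop:step}.

At step $i$, the set $\Sigma(E_0)\cap W$ is covered by at most $N_+^{ij}$ disjoint compact cells, of diameter at most $C(2/\lambda)^{ij}$. So it is totally disconnected, and its dimension is at most $\log N_+/\log(\lambda/2)<\mathfrak b$.

Next, at each step keep $N_-^j$ subcells as in Proposition \ref{prop:step}(c). They define a Cantor set in $\partial E_0$. Distinct cells of step $i$ are at distance at least $c(2\lambda)^{-ij}$. By the mass distribution principle, this Cantor set has dimension at least $\log N_-/\log(2\lambda)>\mathfrak a$. Its points are singular, since at arbitrarily small scales $\partial E_0$ is close to a rotated copy of $\bC\times\R^K$ there.

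Choose a real-analytic norm in the interior of the admissible set, and let $E_0$ be given by Lemma \ref{lem:exist}. Rescale $E_0$ along a nested sequence of the cells just kept. The rotations involved form a finite group. So a subsequence converges to an entire minimizer $E$ for a rotated norm $\Phi$, which is again analytic and in the interior of the admissible set.

Being modelled on an element of $\cS_0$ is a closed condition. It therefore holds for $E$, and for the limits of the rescalings to each ancestor cell. The copies of $W$ associated with these ancestors exhaust $\R^N$. This proves (a).

The set $E$ is modelled with the constant $\frac78\eta$. By (P1), for a ball $B'\supset\overline\Omega$ and small $\kappa$, every $\widetilde E$ as in (b) is modelled on the same element of $\cS_0$. Its singular points in $W$ lie near the axis, in $\{|s_i|\le C\ \forall i\}$, with $C$ independent of $m$. By (P2), it has none in $\{1\le r\le R/2,\ |s_i|\le L/20\}$.

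To pass from $W$ to a ball, apply the same remarks to the parent cell, enlarging $B'$ and decreasing $\kappa$. They show that $\widetilde E$ is smooth in $B_{L/20}\cap\{r\ge1\}$. Since $C\sqrt k<L/40$, the ball $B:=B_{L/20}$ satisfies $\Sigma(\widetilde E)\cap B=\Sigma(\widetilde E)\cap W$. This proves (b).
\end{proof}

\begin{corollary}[\textbf{Anisotropic total variation}]\label{cor:TV}
Let $0\le\mathfrak a<\mathfrak b$. There are a real-analytic elliptic norm $\varphi$, a ball $B'\subset\R^N$, an open set $A\Subset B'$, and a minimizer $u:B'\to[0,1]$ of $\int\varphi^o(Du)$ with continuous exterior data, with the following property. For every $t\in(0,1)$, the set $\Sigma(\{u>t\})\cap A$ is totally disconnected and has dimension in $(\mathfrak a,\mathfrak b)$.
\end{corollary}

\begin{proof}
In the notation of Lemma \ref{lem:exist}, prescribe the truncation of $(U-F_M/\delta)/\kappa$ to $[0,1]$ outside $B'$. By the coarea formula, $\{u>t\}$ minimizes the perimeter with exterior datum $\{F_M<\delta(U-\kappa t)\}$. The proof of Lemma \ref{lem:exist} applies to these data, with $2\kappa$ in place of $\kappa$. So every such level set is modelled on an element of $\cS_0$. Take for $A$ the interior of $W$.
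\end{proof}

\begin{remark}
By \cite{BNK}, the subgraph of $u$ is a cartesian minimizer for the norm that is cylindrical over $\varphi$. Corollary \ref{cor:TV} shows that the exceptional set in the regularity theorem of \cite{BNK} can have fractal horizontal sections at all heights in an interval.
\end{remark}

\begin{remark}
We do not know the least $N$ for which Theorem \ref{thm:main} holds. In particular, we do not know whether singular points in $\R^4$ are isolated. The construction does not apply to the Euclidean perimeter, for which the monotonicity formula excludes the rotating hypersurface $M$.
\end{remark}

\appendix
\section{}

\subsection{Proof of Proposition \ref{prop:rot}}
Write $\zeta=q+i\psi$, so that $q=|x'|^2-|x''|^2$ and $\psi=2x'\cdot x''$. On $S$ the normal is $\nu=\bar x$. Let $\Box:=\Delta_{x'}-\Delta_{x''}$, and let $\Box_S$ be the difference of the Laplacians of the two factors of $S$. For one-homogeneous $\Psi$, the $\Psi$-mean curvature of $\bC$ at $x\in S$ is $(\Box\Psi)(\bar x)$, and
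\begin{equation}\label{box}
\Box\Psi=\Box_S\Psi+2(m-1)\partial_\nu\Psi\qquad\text{on }S.
\end{equation}

Let $\cJ_\Psi$ be the $\Psi$-Jacobi operator of $\bC$, which is linear in $\Psi$. Put $\cL_\Psi f:=r\cJ_\Psi(rf)$. Its adjoint on $S$ is $\cL_\Psi^*f=r^{n+1}\cJ_\Psi(r^{1-n}f)$. For the Euclidean norm we obtain $\cL=\Delta_S+4(m-1)$, whose kernel is $\cR$. Below, ``invariant'' refers to $x\mapsto e^{it}x$.

Fix a nonzero, symmetric, traceless $m\times m$ matrix $B$. Write $x^TBx=q_B+i\psi_B$ and $h_B:=\bar x^TBx$. Consider the invariant functions
$$\Psi_0:=\frac{q^2+\psi^2}{r^3},\qquad \Psi_1:=\frac{qq_B+\psi\psi_B}{r^3}+(m-3)\frac{h_B}r,\qquad \Psi_*:=r+\kappa(t\Psi_1-\Psi_0).$$
We take first $t>0$ and then $\kappa>0$ small. On $S$ we have
$$\Box_S\psi^2=0,\quad \Box_S(\psi\psi_B)=-8q_B,\quad \Box_Sh_B=-4mq_B,\quad \partial_\nu\Psi_0=0,\quad \partial_\nu\Psi_1=2(m-2)q_B .$$
By \eqref{box}, $\bC$ is $\Psi_*$-stationary. By invariance, $\cL_{\Psi_*}\psi=0$.

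{\it Step 1: the other rotations decay.} Since $\Box_S\cR=0$, formula \eqref{box} gives $\int_S\varrho\,\Box\Psi=2(m-1)\int_S\varrho\,\partial_\nu\Psi$ for $\varrho\in\cR$. The same holds on every rotated copy $S'$ of $S$. Differentiate this identity, using $\varrho(\bar x)=-\varrho(x)$. For $\Psi=\Psi_0,\Psi_1$ we find that, on $\cR$, the bilinear form of $\cL_\Psi$ is $2(m-1)$ times the Hessian of $S'\mapsto\int_{S'}\Psi$.

Let $A$ be a traceless symmetric involution, with blocks $A_{++}$ and $A_{+-}$ relative to the two factors of $S'$. The fourth moments of the sphere show that the mean of $(x\cdot Ax)^2$ over $S'$ is
$$\frac1{m+2}+\frac{2|A_{+-}|^2-(\tr A_{++})^2}{m^2(m+2)}.$$
Apply this to $q$ and $\psi$, when the first factor of $S'$ spans the graph of a small matrix $T$. The second order term of $\int_{S'}\Psi_0$ is a positive multiple of
$$|T-T^T|^2+2\big(m|T|^2-(\tr T)^2\big).$$
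This is nonnegative, and vanishes only for $T\in\R I$, which corresponds to $\psi$. So for small $t$ the form of $\cL_{t\Psi_1-\Psi_0}$ on $\cR$ is nonpositive, with kernel $\R\psi$.

For $\kappa=0$, the operator $r^{2-\gamma}\cJ_{\Psi_*}r^\gamma$ equals $\cL+(\gamma-1)(\gamma+n-1)$. By Lyapunov--Schmidt reduction, for small $\kappa$ it has $m^2$ roots $\gamma$ near $1$. They are $1-\kappa e/n+o(\kappa)$, where $e$ runs over the eigenvalues of the form above. Hence $\gamma=1$ is a simple root, and the others have real part greater than $1$.

{\it Step 2: the cokernel.} Let $\Psi$ be $\Psi_0$ or $\Psi_1$. Since $r\psi$ is a Jacobi field,
$$\cL_\Psi^*\psi=-n\psi^{-1}\div_S(\psi^2V),$$
where $V$ is the part of $D^2\Psi(\nu)x$ tangent to $S$. As $\Psi(\bar x)=\Psi(x)$, we have $V=\overline{\nabla_S\partial_\nu\Psi}-\nabla_S\Psi$. Therefore
$$\cL_\Psi^*\psi=n\cL(\psi\Psi)-n\Box_S(\psi\,\partial_\nu\Psi).$$
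Now $\Box_S=\cL$ on functions linear in $x''$, and $\Box_S=-\cL$ on functions linear in $x'$. So $\Box_S(\psi q_B)=\cL(\psi h_B)$, and
$$\cL^*_{\Psi_0}\psi=n\cL\psi^3,\qquad \cL^*_{\Psi_1}\psi=n\cL\phi,\qquad \phi:=\psi^2\psi_B-(m-1)\psi h_B .$$
By Step 1, the kernel of $\cL^*_{\Psi_*}$ is spanned by
$$\psi^*=\psi+n\kappa(\psi^3-t\phi)+\kappa\varrho_\kappa+O(\kappa^2),$$
with $\varrho_\kappa$ bounded in $\cR$. Like $\psi$, the function $\psi^*$ is odd under $x\mapsto ix$.

{\it Step 3: a perturbation that forces rotation.} Let $f$ be a smooth function on $S$, supported in $\{\psi\ne0\}$ and even under $x\mapsto ix$. It extends to a smooth, invariant, one-homogeneous function $\Psi_2$. Let $X:=ix+\psi\nu$ be the tangential part of $ix$. Then $Xf=\psi\,\partial_\nu\Psi_2$, $X\psi=0$ and $\div_SX=0$. So \eqref{box} gives
$$\int_S\psi^*\Box\Psi_2=\int_S\frac f\psi\,\mathcal P\psi^*,\qquad \mathcal P:=\psi\Box_S-2(m-1)X .$$
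We have $\mathcal P\psi=\mathcal P\psi^3=0$. Moreover,
$$\Box_S(\psi^2\psi_B)=-16\psi q_B,\qquad \Box_S(\psi h_B)=-4(m+2)\psi q_B,\qquad X\psi_B=2q_B,\qquad Xh_B=2\psi q_B,$$
which gives $\mathcal P\phi=8(m-2)(m+1)\psi^2q_B$.

The elements of $\mathcal P\cR$ have the form $x'\cdot Tx'-x''\cdot Tx''$. If such a function vanishes whenever $x'\perp x''$, it vanishes on $S$. Hence $\mathcal P\phi\notin\mathcal P\cR$, and $\mathcal P\psi^*\not\equiv0$ for small $\kappa$. Choose $f$ so that the integral above is nonzero.

{\it Step 4: the hypersurface.} Put $\Psi(x):=\Psi_*(x)+b\Psi_2(\bar x)$, with $b$ small. Let $S_w$ be the normal graph over $S$, in the sphere, of a function $w\in C^{6,1/2}(S)$ that is orthogonal to $\psi$ and odd under $x\mapsto ix$. Consider
$$M:=\{re^{i\omega\log r}y:\ r>0,\ y\in S_w\}.$$
By invariance, it suffices to make the $\Psi$-mean curvature of $M$ vanish at $r=1$.

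The derivative of this curvature with respect to $(w,\omega)$ at zero is $-\cL_{\Psi_*}w+\omega(n\psi+O(\kappa))$. This is an isomorphism onto the odd functions in $C^{4,1/2}(S)$. The implicit function theorem gives a solution $(w,\omega)$ for each small $b$, and Step 3 shows that $\omega'(0)\ne0$. So we can choose $b$ arbitrarily small, with $\omega\neq0$ and $\pi/2\in(\omega\log\lambda)\mathbb Z$. This proves (a) and (b).

The roots of Step 1 depend continuously on $b$. The simple root remains equal to $1$, with Jacobi field $x\cdot\nu_M=-\omega\,ix\cdot\nu_M$. The fields belonging to the other roots span $\cV_0$, and (d) follows.

Finally, the map $(\vartheta,y)\mapsto e^{i\vartheta}\bar y$ is a covering from $\R\times(S\cap\{\psi\ne0\})$ onto the part of the sphere where $\zeta\ne0$. The image determines $\vartheta$ modulo $\pi/2$. For small $\kappa$ and $b$, the same holds for $(\vartheta,y)\mapsto e^{i\vartheta}\nu_M(y)$ over $\{|\zeta|>\eps\}$. Indeed, this map is $C^1$-close to the previous one, and $\nu_M(iy)=-i\nu_M(y)$. Setting $\mathsf r:=e^{\vartheta/\omega}$ proves (c). \qed

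\end{document}
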